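# Time-Fractional Porous Medium Equations: Optimal Regularity and Structure of the Free Boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bounded nonnegative solutions of $D_t^\alpha u=\Delta u^m$, $0<\alpha<1<m$, with zero Dirichlet data. We prove a differential Harnack inequality with memory. It implies that the pressure $u^{m-1}$ is $C^{1-\alpha}$ in time and, outside the initial support, $C^{2-2\alpha}$ in space. These are the best exponents valid in every dimension. In particular, the pressure is Lipschitz in space in every dimension if and only if $\alpha\le 1/2$.

We then describe the moving free boundary at all times, with no flatness or nondegeneracy assumption. It is the graph of a semiconcave arrival time, and it is $C^{1,\beta}$ outside a closed rectifiable set of dimension at most $N-1$. This bound is attained. In dimensions $N\le3$ there are no singular points at almost every time.

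## 1. Introduction

Flow through a porous material that traps fluid particles for long times is modelled by the porous medium equation with a Caputo time derivative. Bonforte, Gualdani and Ibarrondo [BGI] proved comparison, time monotonicity, $L^p$–$L^\infty$ smoothing and sharp decay for a wide class of such equations. They left regularity beyond boundedness as an open question [BGI, Section 6].

For the Laplacian and $m>1$, the equation degenerates where $u=0$ and produces a free boundary. We address the two basic regularity questions in this case: how smooth the solution is across the free boundary, and what the free boundary looks like.

**Optimal regularity.** When $\alpha=1$ and $N\ge2$, the pressure can fail to be Lipschitz when a hole in the support closes [AG]. Holes also close when $\alpha<1$, but memory limits the resulting singularity. The mechanism is the pointwise inequality $\partial_t^{1-\alpha}u^m\le Cu$, which plays the role of the Aronson–Bénilan estimate [AB]. It yields exponents that depend on neither $m$ nor $N$, and focusing solutions show that these are optimal.

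**The free boundary.** We prove a dichotomy like Caffarelli's for the obstacle problem [Ca]. At a regular point the interface is a $C^{1,\beta}$ hypersurface and obeys a Darcy law with memory. At a singular point the dry set lies in a thin cusp. The singular set is small, and most times do not meet it.

**The method.** The function $w=I^\alpha u^m$ solves a *convex* equation, which outside the initial support reads $\partial_t^\alpha w=(\Delta w)^m$. First derivatives of $w$ solve the linearized equation, while $u$ and the pure second derivatives of $w$ are supersolutions. We compare these functions with one another.

**Related results.** Hölder estimates with a Caputo derivative are due to Zacher [Za] and to Allen, Caffarelli and Vasseur [ACV1] for uniformly elliptic problems. See [ACV2, DNA] for degenerate models that are also nonlocal in space. Kametaka [Ka] found the large-time profile on bounded domains. Gómez-Castro, Płociniczak and Vázquez [GPV] constructed the self-similar solutions and computed their behaviour at the interface. We know of no published regularity theorem for the free boundary of general solutions when $\alpha<1$.

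For $\alpha=1$, Hölder continuity of the interface is proved in [CF], and higher regularity for large times or under flatness in [CVW, CW, KKV]; see also [LWZ]. For singular sets and arrival times in the Stefan and Hele-Shaw problems, see [FRS, CKM].

Several of our tools are adapted from earlier work:

- Differentiating in the size of the datum comes from [BC], and from [BGI] in the Caputo setting.
- The function $w$ is a Baiocchi-type transform, and it underlies the Green function method of [BGI].
- Our Bernstein argument follows [CC, Chapter 9], and our barriers imitate those of the obstacle problem [Ca].
- Improving a cone of monotonicity is the strategy of [CW].
- Counting singular times follows [FRS], and the case $N=3$ uses a Sard-type argument as in [Ba].

### 1.1. Main theorems

Let $0<\alpha<1<m$ and let $\Omega\subset\mathbb R^N$ be a smooth bounded domain. Let $0\le u_0\in L^\infty(\Omega)$, $u_0\not\equiv0$. We consider
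$$D_t^\alpha u=\Delta u^m\ \text{ in }(0,\infty)\times\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad u(0)=u_0.\tag{CPME}$$
Write $I^af(t)=\Gamma(a)^{-1}\int_0^t(t-s)^{a-1}f(s)\,ds$.

**Definition 1.1.** A function $u$ is a solution if, on bounded time intervals, $u\in L^{m+1}_{t,x}$ and $v=|u|^{m-1}u\in L^2_tH^1_0$, and if $w=I^\alpha v$ satisfies $u=u_0+\Delta w$.

The $H^*$-solution constructed in [Ak, LL] has these properties [BGI, Theorem 3.2 and Proposition 4.2]. Lemma 2.1 shows that the solution is unique, nonnegative and bounded. Set
$$p=u^{m-1},\qquad M=\|u_0\|_\infty,\qquad \mathcal O=\Omega\setminus\operatorname{supp}u_0.$$
Note that $w_t$ is the Riemann–Liouville derivative of order $1-\alpha$ of $u^m$.

**Theorem 1.2 (Differential Harnack inequality and optimal regularity).** *The solution is continuous for $t>0$, and the following hold.*

i) *Almost everywhere in $(0,\infty)\times\Omega$,*
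$$0\le w_t\le\frac{\alpha m\,\Gamma(1-\alpha)}{m-1}\,\frac{M^{m-1}}{t^{1-\alpha}}\;u.\tag{1.1}$$
*Moreover, for $0<s<t$ and $x\in\Omega$,*
$$|p(t,x)-p(s,x)|\le C(\alpha,m)\,M^{m-1}\Big(\frac{t-s}{t}\Big)^{1-\alpha}.\tag{1.2}$$

ii) *$p(t,\cdot)\in C^{2-2\alpha}_{\rm loc}(\mathcal O)$, locally uniformly in $t$. This means $C^{0,1}$ if $\alpha=1/2$, and $C^{1,1-2\alpha}$ if $\alpha<1/2$.*

iii) *If $\alpha\le1/2$ and $\alpha m\le1$, then $D_t^\alpha u=\Delta u^m$ is locally bounded in $(0,\infty)\times\mathcal O$.*

The *arrival time* at $x\in\mathcal O$ is $T(x)=\sup\{t\ge0: w(t,x)=0\}$.

**Theorem 1.3 (Sharpness).** *Let $N\ge2$, $\Omega=B_3$, $u_0=\mathbf 1_{\{1<|x|<2\}}$ and $t_0=T(0)$. There is $\theta_N<2-\alpha$, with $\theta_N\le2-2\alpha+C(\alpha,m)N^{-1/2}$ for large $N$, such that*
$$p(t_0,0)=0,\qquad p(t_0,x)\ge c|x|^{\theta_N}\quad\text{near }x=0.$$
*Consequently, neither exponent in Theorem 1.2 can be raised by an amount independent of $N$. For large $N$, the pressure is not Lipschitz in $x$ if $\alpha>1/2$, and $\Delta u^m$ is unbounded near $(t_0,0)$ if $\alpha m>1$.*

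**Theorem 1.4 (Arrival time and regular points).** *In $\mathcal O$ we have $0<T<\infty$ and $\{u>0\}=\{t>T(x)\}$. The function $T$ is locally semiconcave. Let $D^+T$ be its superdifferential, and define the relatively closed set*
$$\Sigma=\{x\in\mathcal O:\ 0\in D^+T(x)\}.$$
*Near each $x_0\in\mathcal O\setminus\Sigma$, $T$ is $C^{1,\beta}$ for some $\beta>0$, and $\nabla T\ne0$. With $\sigma=\frac{2-\alpha}{m-1}$,*
$$\frac{p(t,x)}{(t-T(x))^{2-\alpha}}\longrightarrow\frac{\Gamma(1+\sigma)}{\Gamma(1+m\sigma)}\,\frac1{|\nabla T(x_0)|^{2}}\qquad\text{as }(t,x)\to(T(x_0),x_0),\ t>T(x).\tag{1.3}$$

Since $1/|\nabla T|$ is the speed of the front, (1.3) is Darcy's law for this model. For the self-similar solution it gives the constant found in [GPV].

**Theorem 1.5 (The singular set).**

i) *Locally in $\mathcal O$ there are $C,\delta>0$ with the following property. For $x\in\Sigma$ and small $r$, there is a unit vector $e$ such that*
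$$\big(\Sigma\cup\{u(T(x),\cdot)=0\}\big)\cap B_r(x)\subset\{y:\ |(y-x)\cdot e|\le Cr^{1+\delta}\}.$$

ii) *$\Sigma$ is countably $(N-1)$-rectifiable and $\dim_H\Sigma\le N-1$. There are data for which $\Sigma$ contains a sphere.*

iii) *The set of singular times $T(\Sigma)$ has dimension at most $(N-1)/2$. If $N\ge3$, then $\dim_H(\Sigma\cap\{T=t\})\le N-3$ for almost every $t$.*

iv) *If $N\le3$, then for almost every $t$ the whole interface $\partial\{u(t)>0\}\cap\mathcal O$ is locally a $C^{1,\beta}$ hypersurface.*

### 1.2. Notation

We extend $u,v,w$ by zero to $t\le0$ and write
$$\partial^\alpha f(t)=c_\alpha\int_0^\infty\frac{f(t)-f(t-s)}{s^{1+\alpha}}\,ds,\qquad c_\alpha=\frac{\alpha}{\Gamma(1-\alpha)}.$$
Set $b=\frac\alpha{m-1}$ and $\kappa=\frac{2m}{m-1}$. Then
$$mb=b+\alpha,\qquad m(\kappa-2)=\kappa,\qquad \kappa-b=\sigma+2=m\sigma+\alpha.$$
A point is *wet* if $u>0$ there, and *dry* otherwise. An estimate holds *locally* if it holds on every set $(-\infty,t_*]\times\mathcal O'$ with $\mathcal O'\Subset\mathcal O$, with constants that may depend on this set and on $u$.

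## 2. Discretized problem

We first derive the estimates for a scheme whose solutions are smooth in $x$. Discretization destroys the time scaling, so we differentiate with respect to the size $\lambda$ of the datum instead.

Fix $t_*>0$ and a compact range of $\lambda>0$. In this section constants are independent of $\lambda$ and of the time step $\tau\in(0,1)$, and $o(1)$ refers to $\tau\to0$.

### 2.1. The scheme and its convergence

Define $c_j>0$ by $\sum_{j\ge1}c_jz^j=1-(1-z)^\alpha$, so that $\sum c_j=1$. Put
$$D_\tau^\alpha X(t)=\tau^{-\alpha}\sum_{j\ge1}c_j\big(X(t)-X(t-j\tau)\big).$$
For convex $H\in C^1$ we have $D^\alpha_\tau H(X)\le H'(X)D_\tau^\alpha X$. For $t\in((k-1)\tau,k\tau]$, $k\ge1$, log-convexity of $\Gamma$ gives
$$k_\tau(t):=D_\tau^\alpha\mathbf 1_{(0,\infty)}(t)=\frac{\tau^{-\alpha}\,\Gamma(k-\alpha)}{\Gamma(1-\alpha)\Gamma(k)}\ge\frac{(k\tau)^{-\alpha}}{\Gamma(1-\alpha)}.\tag{2.1}$$

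Let $\varphi(s)=(s+\tau)^m-\tau^m$ for $s\ge0$, extended to a smooth convex function on $\mathbb R$ with $\inf\varphi'>0$. Choose $f=f_\tau\in C_c^\infty(\Omega)$ with $0\le f\le M$ and $f\to u_0$ in $L^2$. We require $f$ to vanish on any given compact subset of $\mathcal O$ when $\tau$ is small.

In this section $u,w$ denote the solution of
$$D_\tau^\alpha w=\varphi(u),\qquad u=\lambda f+\Delta w\quad(t>0),\qquad w|_{\partial\Omega}=0,\tag{2.2}$$
with $u=w=0$ for $t\le0$. They are constant in time on each interval $((k-1)\tau,k\tau]$. Each step is a monotone semilinear elliptic problem. It has a unique classical solution, which is smooth in $(\lambda,x)$ by elliptic regularity and the implicit function theorem.

**Lemma 2.1.** *We have $0\le u\le\lambda M$, $u_\lambda\ge0$, $w\ge0$ and $w+|\nabla w|\le C$. If $(\bar u,\bar v,\bar w)$ is a solution of (CPME) with datum $\lambda u_0$, then $u\to\bar u$ in $L^2((0,t_*)\times\Omega)$ and $w\to\bar w$ in $L^2(0,t_*;H_0^1)$.*

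*Proof.* Applying $\Delta$ to (2.2) gives
$$D_\tau^\alpha u=\Delta\varphi(u)+\lambda k_\tau f,\qquad u|_{\partial\Omega}=0.\tag{2.3}$$
The bounds on $u$ follow by induction on the step from the elliptic maximum principle. The sign of $u_\lambda$ follows in the same way after differentiating (2.3). The bounds on $w$ follow from (2.2) and elliptic estimates.

Let $X=w-\bar w$. If $Y\ge0$ vanishes for $t\le0$, then $\int_0^{t_*}D_\tau^\alpha Y\ge0$. Hence
$$\iint D_\tau^\alpha X\,\Delta X\le-\tfrac12\iint D_\tau^\alpha|\nabla X|^2\le0.$$
The operator $D^\alpha_\tau I^\alpha$ has Laplace multiplier $\big((1-e^{-z\tau})/(z\tau)\big)^\alpha$. This is bounded by one on $\operatorname{Re}z>0$ and tends to one, so $D_\tau^\alpha\bar w\to\bar v$ in $L^2$.

Thus $D_\tau^\alpha X=u^m-\bar v+o(1)$ and $\Delta X=u-\bar u+o(1)$ in $L^2$. It follows that $\iint(u^m-\bar v)(u-\bar u)\to0$, so $u\to\bar u$ in $L^{m+1}$. The convergence of $w$ follows. ∎

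### 2.2. The linearized estimates

From now on $t$ runs over the grid times $t\le t_*$. Set
$$A=\varphi'(u),\qquad L_\tau=D_\tau^\alpha-A\Delta,\qquad Z=\lambda w_\lambda-w.$$
The operator $L_\tau$ satisfies a maximum principle. Suppose $\phi\ge0$ on the lateral boundary and for $t\le0$, and $L_\tau\phi\ge0$ wherever $\phi<0$. Then $\phi\ge0$, because $L_\tau\phi<0$ at a negative minimum.

**Proposition 2.2.** *The following hold.*

i) *$w_{\lambda\lambda}\ge0$, $Z\ge0$ and $\lambda w_\lambda\le C$.*

ii) *$\lambda w_\lambda\le\big(m\Gamma(1-\alpha)(\lambda M)^{m-1}t_*^\alpha+o(1)\big)\,u$.*

iii) *On compact subsets of $\mathcal O$, for every unit vector $\nu$ in the variables $(\lambda,x)$,*
$$|\nabla w|\le CZ+o(1),\qquad w_{\nu\nu}\ge-CZ-o(1).$$

*Proof.* **• Step 1. Global estimates.** From (2.2) and (2.3),
$$L_\tau w_\lambda=Af,\qquad L_\tau w_{\lambda\lambda}=\varphi''(u)u_\lambda^2,\qquad L_\tau u=\varphi''(u)|\nabla u|^2+\lambda k_\tau f.$$
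Hence $w$ is convex in $\lambda$. It vanishes at $\lambda=0$, so $w\le\lambda w_\lambda\le w|_{2\lambda}\le C$. This is i).

If $K\ge\sup A/k_\tau$, then $L_\tau(Ku-\lambda w_\lambda)\ge\lambda f(Kk_\tau-A)\ge0$. Now ii) follows from (2.1). In this step the memory of the datum absorbs the source term.

**• Step 2. Semiconvexity.** In a ball where $f=0$,
$$L_\tau w_\nu=0,\qquad L_\tau w_{\nu\nu}=\varphi''(u)u_\nu^2\ge0.$$
Let $q=(w_{\nu\nu})_-$ and $E=|\nabla w_\lambda|^2+|D_x^2w|^2$. Since $w_{\lambda\lambda}\ge0$, we have $q^2\le5E$. For a spatial cutoff $\eta$, put
$$\Psi=\eta^2q^2+C_1\big(w_\lambda^2+|\nabla w|^2\big).$$
Where $q>0$, the convexity inequality for $D^\alpha_\tau$ gives $L_\tau q^2\le-2A|\nabla q|^2$. Therefore
$$L_\tau\Psi\le A\big(-2\eta^2|\nabla q|^2+8\eta q|\nabla\eta||\nabla q|+q^2|\Delta\eta^2|-2C_1E\big)\le A(Cq^2-2C_1E).$$
For large $C_1$ this is negative. So the maximum of $\Psi$ is attained where $\eta q=0$. Thus $w_{\nu\nu}\ge-C$ on compact subsets of $\mathcal O$.

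**• Step 3. Localization.** Let $\psi$ be $\pm w_{x_i}$ or $w_{\nu\nu}$. On a ball $\overline B_R(y)\subset\mathcal O$ we know that $L_\tau\psi\ge0$ and $\psi\ge-C_2$. Put
$$\mathcal B=e^{t-t_*}\big(\epsilon_0|x-y|^\kappa+\epsilon_\tau\big).$$
We have $D^\alpha_\tau\mathcal B\ge\mathcal B/2$ and $m(\kappa-2)=\kappa$. So $D_\tau^\alpha\mathcal B\ge\varphi(\Delta\mathcal B)$ for a small $\epsilon_0(N,m)$ and a suitable $\epsilon_\tau=o(1)$. By convexity of $\varphi$,
$$L_\tau(\mathcal B-w)=D_\tau^\alpha\mathcal B-\varphi(u)-\varphi'(u)(\Delta\mathcal B-u)\ge0.$$
Take $\delta=\epsilon_0e^{-t_*}R^\kappa/C_2$. Then $Z+\mathcal B+\delta\psi=\lambda w_\lambda+(\mathcal B-w)+\delta\psi$ is a supersolution. It is nonnegative on $\partial B_R(y)$ and for $t\le0$, hence everywhere. At $x=y$ this gives $\delta\psi\ge-Z-\epsilon_\tau$. ∎

## 3. Continuous problem

From now on $u,v,w$ belong to the solution of (CPME). The solution with datum $\lambda u_0$ is $\lambda u(\lambda^{1/b}t,x)$, and its potential is $w^\lambda=\lambda w(\lambda^{1/b}t,x)$. In particular,
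$$\lambda\partial_\lambda w^\lambda-w^\lambda=b^{-1}t\,\partial_tw^\lambda.$$
The function $w$ is continuous, since it is the fractional integral of a bounded function and is uniformly Lipschitz in $x$.

We pass to the limit in Lemma 2.1 and Proposition 2.2, in the sense of distributions in $(\lambda,t,x)$. As $t_*$ is arbitrary, we obtain (1.1) and
$$t^bu\ \text{ and }\ t^{1+b}w_t\ \text{ are nondecreasing in }t,\tag{3.1}$$
$$|\nabla w|\le Cw_t\quad\text{locally}.\tag{3.2}$$
The second statement in (3.1) is the convexity in $\lambda$. Restricting to $t=1$ by continuity, we also find that $W(\lambda,x)=\lambda w(\lambda^{1/b},x)$ satisfies
$$D^2_{\lambda,x}W\ge-C\,W_\lambda\,\mathrm{Id}\quad\text{on compact subsets of }(0,\infty)\times\mathcal O.\tag{3.3}$$

### 3.1. Continuity and comparison

By (1.1), $w$ is locally Lipschitz for $t>0$. Hence $v=I^{1-\alpha}w_t=\partial^\alpha w$ is locally Hölder continuous in $(0,\infty)\times\Omega$. By Schauder estimates $w$ is $C^2$ in $x$ in $\mathcal O$, and
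$$\partial^\alpha w=(\Delta w)^m,\qquad \Delta w=u\qquad\text{pointwise in }(0,\infty)\times\mathcal O.\tag{3.4}$$
Since $w_t\ge0$, the formula $v=I^{1-\alpha}w_t$ gives
$$v(t)-v(s)\le C(\alpha)\,(t-s)^{1-\alpha}\operatorname*{ess\,sup}_{(s,t)}w_t\qquad(s<t).\tag{3.5}$$

Let $L=\partial^\alpha-mu^{m-1}\Delta$. For bounded continuous functions that are locally Lipschitz in $t$ and $C^2$ in $x$, it satisfies the same maximum principle as $L_\tau$, with the same proof. By convexity,
$$\partial^\alpha\tilde w\ge(\Delta\tilde w)^m\ \text{ and }\ \Delta\tilde w\ge0\quad\Longrightarrow\quad L(\tilde w-w)\ge0.\tag{3.6}$$
For $h>0$ and a small $\epsilon_0(N,m)$, this applies in $\{t\le t_1\}$ to
$$\mathcal B(t,x)=\epsilon_0\,h^{-b}e^{(t-t_1)/h}\,|x-y|^\kappa,\tag{3.7}$$
because $\partial^\alpha\mathcal B=h^{-\alpha}\mathcal B$.

**Lemma 3.1.** *Let $\overline B_\rho(y)\subset\mathcal O$ and $0<h\le t_1$. Suppose that $w(t_1-h,\cdot)=0$ in $\overline B_\rho(y)$, and that $w(t_1,\cdot)\le\epsilon_0e^{-1}\rho^\kappa h^{-b}$ on $\partial B_\rho(y)$. Then $w(t_1,y)=0$.*

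*Proof.* Since $w$ is nondecreasing in time, the maximum principle applies to $\mathcal B-w$. ∎

### 3.2. The arrival time

By (3.1) and continuity, $\{u>0\}=\{w>0\}=\{t>T\}$ in $\mathcal O$. Since $w\le Ct^\alpha$, Lemma 3.1 with $h=t_1$ shows that $T$ is locally bounded away from zero.

Consequently (3.4) holds for all $t\in\mathbb R$, and (3.6) applies to all space-time translates of $w$. Also, $\Delta v=\partial^\alpha u$ in distributions in $\mathbb R\times\mathcal O$. From (3.1) we get, locally,
$$v(s)-v(t)\le C\,v(t)\min\{t-s,1\},\qquad u(s)\le Cu(t)\qquad(s\le t).\tag{3.8}$$
The formula $w=I^\alpha v$ then yields
$$c\,h^\alpha v(t)\le w(t+h)\quad(0<h\le t),\qquad w(t)\le C(t-T)_+^\alpha\,v(t).\tag{3.9}$$

The first inequality in (3.9) holds in all of $\Omega$, with $c=c(\alpha,m)$. Since $w\le(-\Delta)^{-1}u_0$, it shows that $u\to0$ uniformly as $t\to\infty$. So $w\to(-\Delta)^{-1}u_0>0$ uniformly, and $T$ is locally bounded.

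**Proposition 3.2.** *$T$ is locally Lipschitz and locally semiconcave in $\mathcal O$.*

*Proof.* Take a ball $B\Subset\mathcal O$ and a number $\lambda_2>\sup_BT^b$. The function $W$ vanishes for small $\lambda$. We extend it by zero to $\lambda\le0$, so that (3.3) holds on $(-\infty,\lambda_2)\times B$ with one constant $C$. Put
$$q=s-\tfrac{C^2}2|x|^2,\qquad g=-C^{-1}\log q,\qquad F(s,x)=W(g(s,x),x),$$
on the convex set $\{x\in B,\ q>e^{-C\lambda_2}\}$.

For $\xi=(\xi_0,h)$ we have $D^2g[\xi,\xi]=C(Dg\cdot\xi)^2+C|h|^2/q$. The chain rule and (3.3) give
$$D^2F[\xi,\xi]\ge C\,W_\lambda\,|h|^2\,(1/q-1)\ge0,$$
because $W_\lambda=0$ where $q>1$. The computation is justified by mollifying $W$, which preserves (3.3).

So $F$ is convex and nonnegative. Its zero set $\{s\ge e^{-CT^b}+\frac{C^2}2|x|^2\}$ is therefore convex. Thus $e^{-CT^b}$ is semiconvex and locally Lipschitz. Finally, $T$ is a smooth decreasing function of $e^{-CT^b}$. ∎

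## 4. Optimal regularity

### 4.1. Proof of Theorem 1.2

The equation $\Delta u^m=\partial^\alpha u$ is invariant under
$$\hat u(t,x)=a^{-1}u(t_0+ht,x_0+rx),\qquad r^2=a^{m-1}h^\alpha.\tag{4.1}$$
If $u$ is a continuous nonnegative solution, the time average $V_h=h^{-1}\int_{-h}^0u^m\,dt$ satisfies
$$|\Delta V_h(x)|\le Ch^{-\alpha}\sup_{t\le0}u(t,x).\tag{4.2}$$
Indeed, $\big|\int_{-h}^0(u(t)-u(t-s))\,dt\big|\le\min\{s,h\}\sup u$.

**Lemma 4.1.** *Let $u\ge0$ be a bounded continuous solution in $(-\infty,0]\times B_{2R}$. Assume that*
$$u(s,x)\le C_0u(0,x)\quad(s\le0),\qquad u(0,x)\le C_0\big(u(s,x)+1\big)\quad(-1\le s\le0).$$
*Then $\sup_{B_R}u(0,\cdot)\le C(u(0,0)+1)$, with $C=C(N,\alpha,m,R,C_0)$.*

*Proof.* By (4.2), $V=1+V_1$ satisfies $|\Delta V|\le Cu(0,\cdot)\le CV$. Apply the elliptic Harnack inequality to $V$. ∎

Suppose that $p(t)\le C(p(s)+(t-s)^\mu)$ locally for $s\le t$. Using (4.1) with $a^{m-1}=h^\mu$, the lemma gives
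$$\sup_{B_r(x_0)}p(t_0,\cdot)\le C\big(p(t_0,x_0)+r^{2\mu/(\mu+\alpha)}\big).\tag{4.3}$$

**• Step 1. Time regularity.** We have already proved (1.1). Estimate (1.2) is trivial for $s<t/2$, so let $s\ge t/2$.

If $u(t)>u(s)$, then $p(t)-p(s)\le(v(t)-v(s))/u(t)$, and we apply (3.5), (1.1) and (3.1). Otherwise (3.1) gives $0\le p(s)-p(t)\le(1-(s/t)^\alpha)M^{m-1}$. This proves i). Hence (4.3) holds with the exponent $\theta=2-2\alpha$.

**• Step 2. A bound on $\Delta u^m$ when $\alpha\le1/2$.** Locally, $\partial^{1-\alpha}v=w_t\le Cu$ in distributions. The negative part of $v(t)-v(t-s)$ is controlled by (3.8). Mollifying in time and using Fatou's lemma, we find
$$\int_0^\infty|v(t)-v(t-s)|\,s^{\alpha-2}\,ds\le Cu(t).$$
At a wet point put $h=u(t)^{(m-1)/(1-\alpha)}$. For $s<h$, use $|u(t)-u(t-s)|\le u(t)^{1-m}|v(t)-v(t-s)|$ and $s^{-1-\alpha}\le h^{1-2\alpha}s^{\alpha-2}$. For $s>h$, use (3.8). This gives
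$$\int_0^\infty|u(t)-u(t-s)|\,s^{-1-\alpha}\,ds\le Cu\,h^{-\alpha}=Cu^{\frac{1-\alpha m}{1-\alpha}}.\tag{4.4}$$
At a dry point the integral vanishes. This proves iii). It also bounds $|\Delta v|$ in the wet set for every $m>1$.

**• Step 3. Space regularity.** Let $a=u(t_0,x_0)>0$ and $\rho=c_0\,p(t_0,x_0)^{1/\theta}$. For small $c_0$, (4.3) shows that $u(t_0,\cdot)\asymp a$ in $B_{2\rho}(x_0)$.

Rescale by (4.1) with $r=\rho$, so that $h\asymp\rho^2$. On $(-\infty,0]\times B_2$ the function $\hat u$ is bounded, and $\hat v$ is bounded in $C^{1-\alpha}_t$. We claim that $\hat v(0,\cdot)$ is bounded in $C^\theta(B_1)$.

If $\alpha\le1/2$, then (4.4) bounds $\Delta\hat v(0,\cdot)$, and the claim follows. If $\alpha>1/2$, let $F_j=V_{4^{-j-1}}-V_{4^{-j}}$, with the averages formed from $\hat v$. Then $|F_j|\le C2^{-j\theta}$, and $|\Delta F_j|\le C2^{j(2-\theta)}$ by (4.2). The interior gradient estimate gives $|\nabla F_j|\le C2^{j(1-\theta)}$ in $B_1$. Since $\hat v(0,\cdot)=V_1+\sum_{j\ge0}F_j$ and $\theta<1$, the claim follows.

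As $\hat v(0,\cdot)\asymp1$, scaling back gives $[p(t_0,\cdot)]_{C^\theta(B_\rho(x_0))}\le C$. If $\theta>1$, it also gives $|\nabla p(t_0,x_0)|\le C\rho^{\theta-1}$, while $\nabla p=0$ at dry points by (4.3).

Now take two nearby points $x,y$. Either one lies in the ball attached to the other, or $p\le C|x-y|^\theta$ at both. In the latter case, if $\theta>1$, also $|\nabla p|\le C|x-y|^{\theta-1}$ at both. This proves ii). ∎

### 4.2. Proof of Theorem 1.3

Choose $\varepsilon>0$ and $0<\gamma\le1$ such that, with $q=1+\varepsilon$,
$$q(N-1)-\gamma(N-2)\ge\gamma^2/\varepsilon,\qquad\alpha\varepsilon<m-1.\tag{4.5}$$

**• Step 1. A lower bound on $w_t$.** We return to the scheme (2.2), with radial $f$. In $B_{1/2}$ we have $0\le w_r\le Cr$ and $L_\tau w_r=-A(N-1)r^{-2}w_r$.

Let $\Phi=w_r^qr^{-\gamma}$, which vanishes at the origin, and let $y=rw_{rr}/w_r$. Where $\Phi>0$,
$$L_\tau\Phi\le-\frac{A\Phi}{r^2}\Big[q(N-1)+q\varepsilon y^2-2q\gamma y+\gamma(\gamma+2-N)\Big].$$
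The minimum of the bracket over $y$ is $q(N-1)-\gamma(N-2)-\gamma^2/\varepsilon\ge0$. Moreover $L_\tau Z=Au-\varphi(u)\ge0$, and $\Phi\le CZ+o(1)$ on $\partial B_{1/2}$ by Proposition 2.2.

By the maximum principle, the last inequality holds in $B_{1/2}$. In the limit,
$$w_t\ge c\,r^{-\gamma}w_r^q\qquad\text{a.e. in }(-\infty,t_0+1)\times B_{1/2}.\tag{4.6}$$

**• Step 2. An elliptic inequality at the focusing time.** The function $Y(\rho)=w(t_0,\rho)$ is nondecreasing, and $Y(0)=0$. It is positive for $\rho>0$, since otherwise Lemma 3.1 would keep the origin dry beyond $t_0$.

For $r\le\rho<1/2$ and $h>0$, (4.6) and Young's inequality give
$$\rho w_r-hw_t\le C(\rho^{q+\gamma}/h)^{1/\varepsilon}.$$
Integrating from $(t_0,0)$ to $(t_0-h,\rho)$, we get $w(t_0-h,\rho)\le C(\rho^{q+\gamma}/h)^{1/\varepsilon}$. The right side equals $Y(\rho)/2$ for $h=C'\rho^{q+\gamma}Y(\rho)^{-\varepsilon}$. For this $h$, monotonicity in time gives $\partial^\alpha w(t_0,\rho)\ge ch^{-\alpha}Y(\rho)$. Therefore
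$$\Delta Y=u(t_0,\cdot)\ge c\,\rho^{-k}Y^s,\qquad k=\frac{\alpha(q+\gamma)}m,\quad s=\frac{1+\alpha\varepsilon}m<1.\tag{4.7}$$

**• Step 3. Conclusion.** Let $r_j=\rho(1+2^{-j})/2$. Integrating (4.7) twice gives
$$Y(r_j)\ge c\,4^{-j}\rho^{2-k}\,Y(r_{j+1})^s.$$
Since $Y(r_j)\ge Y(\rho/2)>0$, iteration yields $Y(\rho)\ge c\rho^{(2-k)/(1-s)}$. By (4.7), $p(t_0,x)\ge c|x|^{\theta_N}$ with
$$\theta_N=(m-1)\,\frac{2-\alpha(1+\gamma-\varepsilon)}{m-1-\alpha\varepsilon}.$$

For every $N\ge2$, the choice $\gamma=\sqrt\varepsilon$ with small $\varepsilon$ satisfies (4.5) and gives $\theta_N<2-\alpha$. For large $N$, the choice $\gamma=1$, $\varepsilon=N^{-1/2}$ satisfies (4.5) and gives $\theta_N=2-2\alpha+O(N^{-1/2})$.

The pressure is nonnegative and vanishes at $(t_0,0)$, so it is not $C^{\theta'}$ in $x$ for any $\theta'>\theta_N$. By (4.3), a time exponent $\mu$ requires $2\mu/(\mu+\alpha)\le\theta_N$. This fails for large $N$ if $\mu>1-\alpha$.

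Finally, a bound on $\Delta v$ would give $v(t_0,x)\le C|x|^2$ by Harnack's inequality. If $\alpha m>1$ and $N$ is large, this contradicts $m\theta_N/(m-1)<2$. ∎

## 5. Regular points

We now complete the proof of Theorem 1.4. The superdifferential of a semiconcave function is compact, convex and upper semicontinuous. So $\Sigma$ is relatively closed. Given $x_0\in\mathcal O\setminus\Sigma$, there are a unit vector $e_0$ and $\Lambda\ge1$ such that, almost everywhere near $x_0$,
$$|\nabla T|\le\Lambda,\qquad\partial_{e_0}T\ge1/\Lambda.\tag{5.1}$$
Write $d=t-T(x)$.

**Lemma 5.1.** *For $x$ near $x_0$ and small $d>0$,*
$$w\asymp d^{\sigma+2},\qquad u\asymp d^\sigma,\qquad w_t\asymp d^{\sigma+1}.$$

*Proof.* For $y$ near $x_0$, let $S(r)=\sup_{B_r(y)}w(T(y)+r,\cdot)$. By (5.1), the point $y+\Lambda re_0$ is dry at time $T(y)+r$. Harnack's inequality for $\Delta w=u$, followed by (3.9), gives
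$$S(r)\le Cr^2\sup_{B_{2\Lambda r}(y)}u(T(y)+r,\cdot)\le Cr^2\big(r^{-\alpha}S(2\Lambda r)\big)^{1/m}.$$
Thus $\tilde S(r)=r^{-\sigma-2}S(r)$ satisfies $\tilde S(r)\le C\tilde S(2\Lambda r)^{1/m}$. Since $m>1$, it is bounded.

Next apply Lemma 3.1 with $t_1=T(y)+\rho$ and $h=(1+\Lambda)\rho$. As $(t_1,y)$ is wet, we get $\max_{\partial B_\rho(y)}w(t_1,\cdot)\ge c\rho^{\sigma+2}$. By (3.2), $w(t_1+C\rho,y)\ge c\rho^{\sigma+2}$.

The bounds on $u$ now follow from (3.9). Those on $w_t$ follow from the monotonicity of $t^{1+b}w_t$. ∎

For $y$ near $x_0$ and small $r$, consider the rescalings
$$r^{-\sigma-2}\,w(T(y)+rt,\,y+rx).\tag{5.2}$$
They solve (3.4), and their arrival times vanish at the origin. They satisfy (3.2), (5.1) and Lemma 5.1 with uniform constants. Put $Q_R=(-\infty,R]\times B_R$.

**Lemma 5.2.** *There are $R>1$ and $\epsilon\in(0,1)$ with the following property. Let $w$ be a rescaling (5.2) with $r$ small, let $|e|=1$, and suppose that*
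$$\mu_-w_t\le w_e\le\mu_+w_t\qquad\text{a.e. in }Q_R.$$
*Then such inequalities hold in $Q_1$ for a subinterval of $[\mu_-,\mu_+]$ of length at most $(1-\epsilon)(\mu_+-\mu_-)$.*

*Proof.* Set $\omega=\mu_+-\mu_-$, $x_-=-\Lambda(4\Lambda+3)e_0$ and $R=|x_-|+5$. By Lemma 5.1 we can fix $\eta\in(0,1)$ so that, in $Q_R$,
$$\sup_{\{d\le\eta\}}w+\sup_{\{d\le\eta\}}w_t\le c_0:=\epsilon_0e^{-2\Lambda-1}.$$

**• Step 1. Gain away from the interface.** Let $\rho=\eta/(8\Lambda)$ and $P=(-2\Lambda-2,-2\Lambda-1)\times B_\rho(x_-)$. By (5.1), $T\le-2\Lambda-3$ on $\overline B_2(x_-)$, so $w_t\ge c$ on $P$.

The nonnegative functions $\mu_+w_t-w_e$ and $w_e-\mu_-w_t$ add up to $\omega w_t$. After replacing $e$ by $-e$ if necessary, we may assume that the first has integral at least $c\omega$ over $P$. For small $\tau>0$ put
$$\phi=\tau^{-1}\big(w(t+\tau\mu_+,x-\tau e)-w(t,x)\big).$$
Then $\phi\ge0$ in $Q_{R-1}$, $\iint_P\phi\ge c\omega$, and $L\phi\ge0$ by (3.6).

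Take $(t,x)$ with $t\le1$, $|x|\le2$ and $d\ge\eta$. Join $x_-$ to $x_-+x$ by a segment, and continue to $x$ in the direction $e_0$. Along this path $T\le T(x)$. So on its $2\rho$-neighbourhood, during the times $[t-\eta/2,t]$, we have $d\ge\eta/4$. There the coefficient of $L$ lies between two positive constants.

Apply Lemma A.1, first at $x_-$ with a memory interval that covers $P$. Then apply it along a chain of overlapping balls on the path, with increasing times in $[t-\eta/2,t]$. The number of steps is bounded, and we obtain $\phi(t,x)\ge c_1\omega$.

**• Step 2. Gain up to the interface.** For $y\in B_1$, take $\mathcal B$ from (3.7) with $h=t_1=1$. On $(-\infty,1]\times\overline B_1(y)$ consider
$$\Psi=\phi+\epsilon\omega\Big(\mathcal B-w-\frac{w(t,x)-w(t-\tau,x)}\tau\Big).$$
By (3.6), $L\Psi\ge0$. For $t\le-2\Lambda$ we have $w=0$, so $\Psi\ge0$.

On the rest of the lateral boundary, $\mathcal B\ge c_0$. Where $d\le\eta$, this gives $\Psi\ge0$ by the choice of $\eta$. Where $d\ge\eta$, Step 1 gives $\Psi\ge0$ if $\epsilon$ is small.

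Hence $\Psi(t,y)\ge0$. Since $\mathcal B(t,y)=0$, letting $\tau\to0$ yields $w_e\le(\mu_+-\epsilon\omega)w_t$ in $Q_1$. ∎

*End of the proof of Theorem 1.4.* We start from (3.2) and iterate Lemma 5.2. In $(T(y),y)+rQ_1$ we obtain $\mu_-w_t\le w_e\le\mu_+w_t$ with $\mu_+-\mu_-\le Cr^\beta$.

These inequalities are monotonicity properties of $w$, and so they pass to its positivity set. They give $\mu_-\le-\partial_eT\le\mu_+$ a.e. in $B_{r/(2\Lambda)}(y)$. Hence $T\in C^{1,\beta}$ near $x_0$.

Now let $y\to x_0$ and $r\to0$ in (5.2), and put $a=\nabla T(x_0)$. On each $Q_R$ the rescalings are uniformly Lipschitz and vanish for $t\le-\Lambda R$. Along a subsequence they converge locally uniformly, together with their derivatives $\partial^\alpha$.

The limit satisfies $\nabla w=-a\,w_t$. So it has the form $g(t-a\cdot x)$, and the rescalings of $u$ converge to $G(t-a\cdot x)$, with $G(s)\asymp s_+^\sigma$. From $\partial^\alpha g=G^m$ and $|a|^2g''=G$ we obtain
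$$G^m=|a|^{-2}I^{2-\alpha}G.$$
This equation has the solution $G_*=C_*s^\sigma$, where $C_*^{m-1}=|a|^{-2}\,\Gamma(1+\sigma)/\Gamma(1+m\sigma)$.

If $G\le kG_*$, the equation gives $G\le k^{1/m}G_*$. Iterating, we get $G\le G_*$, and likewise $G\ge G_*$. Taking $y=x$ and $r=t-T(x)$ proves (1.3). ∎

## 6. The singular set

Semiconcavity controls $T$ up to errors of order $r^2$. To see the geometry of $\Sigma$, we must show that a hole of radius $r$ survives much longer than $r^2$. Inequality (1.1) gives only the borderline time $r^2$, so we first improve it.

### 6.1. A gain in fixed dimension

**Proposition 6.1.** *Locally there is $\delta>0$ such that $w_t\le Cu^{1+\delta}$.*

*Proof.* Fix $t_*$ and a ball $B_R(y)\Subset\mathcal O$ with $R\le1$, and let $\zeta=(R-|x-y|)_+$. On $(-\infty,t_*)\times B_R(y)$ we have $w_t\le K_0u$. It suffices to bound $\zeta w_t/u^{1+\delta}$ on the wet part of this set for some $\delta$. Suppose that it is unbounded for every $\delta=1/j$.

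**• Step 1. Rescaling.** The quantity
$$S_\varepsilon=\operatorname*{ess\,sup}\frac{\zeta\,w_t}{u\,(u+\varepsilon)^\delta}$$
is finite and tends to infinity as $\varepsilon\to0$. Choose $\varepsilon$ with $S_\varepsilon\ge j$. Choose $(t_j,x_j)$ where $w_t$ exists and the quotient is at least $(1-1/j)S_\varepsilon$. Set
$$a=u(t_j,x_j),\qquad K=\frac{S_\varepsilon(a+\varepsilon)^\delta}{\zeta(x_j)},\qquad h^{1-\alpha}=\frac{a^{m-1}}K,\qquad r^2=Kh.$$
Then $a^\delta\le K\le2K_0$ and $a^\delta\le2K_0\zeta(x_j)/j$. For large $j$ it follows that $r\le Ca^{(m-1-\delta)/(2-2\alpha)}\le Ca^\delta$. Hence $h\to0$ and $r/\zeta(x_j)\to0$.

Let $u_j$ be the rescaling (4.1) at $(t_j,x_j)$, and put $v_j=u_j^m$. Let $w_j$ be the corresponding rescaling of $w/(ar^2)$, which solves (3.4). The function $Y_j=\partial_tw_j$ satisfies
$$0\le Y_j\le(1+o(1))\,u_j(1+u_j)^{1/j}\quad\text{in }(-\infty,0]\times B_4,$$
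and $u_j(0,0)=1$, $Y_j(0,0)\ge1-1/j$.

**• Step 2. Compactness.** By (3.5), (3.8) and Young's inequality, the hypotheses of Lemma 4.1 hold uniformly in $j$. So $u_j\le C$ on $(-\infty,0]\times B_2$. On this set $Y_j\le k_ju_j$, with $k_j\to1$.

By (3.5) and (3.8), the functions $v_j$ are equicontinuous in time. By (4.2), their time averages are equicontinuous in space. Along a subsequence, $u_j\to u_\infty$ locally uniformly in $(-\infty,0]\times B_2$. For some $\eta>0$ we have $u_j\ge1/2$ on $[-\eta,0]\times\overline B_\eta$.

**• Step 3. Equality propagates to the past.** Let $\overline w_j^{\,\rho}$ be the mean of $w_j$ over spheres of radius $\rho$. Put
$$\phi=k_j\frac{2N}{\rho^2}\big(\overline w_j^{\,\rho}-w_j\big)-\frac{w_j(t,x)-w_j(t-\tau,x)}\tau+\epsilon.$$
By (3.6), $\phi$ is a supersolution of the equation linearized at $w_j$. For fixed $j$ and $\epsilon>0$, it is nonnegative on $(-\infty,0]\times\overline B_\eta$ when $\rho$ and $\tau$ are small.

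Apply Lemma A.1, and let $\rho,\tau\to0$ and then $\epsilon\to0$. For every $H>\eta$,
$$\int_{-H}^{-\eta}\!\int_{B_{\eta/2}}(k_ju_j-Y_j)\le C_H\big(k_j-Y_j(0,0)\big)\longrightarrow0.$$
So $Y_j-u_j$ is bounded and tends to zero in $L^1_{\rm loc}(Q)$, where $Q=(-\infty,-\eta)\times B_{\eta/2}$.

**• Step 4. Contradiction.** In distributions,
$$(\partial_t-\Delta)u_j=\Delta(Y_j-u_j),\qquad(\partial_t-\Delta)v_j=\partial^\alpha(Y_j-u_j).$$
Thus both $u_\infty$ and $u_\infty^m$ solve the heat equation in $Q$. Since $m>1$, this forces $\nabla u_\infty=0$, and then $\partial_tu_\infty=0$, wherever $u_\infty>0$. By continuity $u_\infty$ is a constant, at least $1/2$, in $Q$.

But $v_j=I^{1-\alpha}Y_j$, with the integral taken over the whole past. Therefore
$$C\ge\int_{B_{\eta/2}}v_j(0,x)\,dx\ge c\int_{-H}^{-\eta}|s|^{-\alpha}\int_{B_{\eta/2}}Y_j\,dx\,ds.$$
The limit of the right side is at least $c'(H^{1-\alpha}-\eta^{1-\alpha})$. This is impossible for large $H$. ∎

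**Corollary 6.2 (Lifetime of holes).** *Locally there is $\delta>0$ such that, for small $\rho$,*
$$T(y)\ge\min_{\overline B_\rho(y)}T+c\,\rho^{2/(1+\delta)}.\tag{6.1}$$

*Proof.* Proposition 6.1, (3.5) and (3.8) give $p\le C(t-T)_+^{1-\alpha+\delta}$, with a new $\delta>0$. Let $t_1=\min_{\overline B_\rho(y)}T+h$. By (3.9),
$$h^b\,w(t_1,\cdot)\le Ch^{(1+\delta)m/(m-1)}\quad\text{in }\overline B_\rho(y).$$
So Lemma 3.1 applies with $h=c\rho^{2/(1+\delta)}$. ∎

### 6.2. Proof of Theorem 1.5

It suffices to work in a ball compactly contained in $\mathcal O$. There $T-C_1|\cdot|^2$ is concave for some $C_1$. If $x\in\Sigma$, then $T(y)\le T(x)+C_1|y-x|^2$. In particular,
$$|T(x)-T(y)|\le C_1|x-y|^2\qquad(x,y\in\Sigma).\tag{6.2}$$

**• Step 1. Flatness.** Let $x\in\Sigma$ and $E=\{y\in B_r(x):T(y)\ge T(x)-C_1r^2\}$. This set contains both $\Sigma\cap B_r(x)$ and the points of $B_r(x)$ that are dry at time $T(x)$.

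By semiconcavity, $T(x)-2C_1r^2\le T\le T(x)+C_1r^2$ on the convex hull of $E$. By (6.1), every ball inside this hull has radius at most $Cr^{1+\delta}$. The width of a convex set is at most $C(N)$ times its inradius, by John's theorem. This proves i), with a unit vector $e=e(x,r)$.

**• Step 2. Dimension and rectifiability.** If $N=1$, then i) shows that $\Sigma$ is discrete. Let $N\ge2$.

Given $\eta>0$, for small $r$ the set $\Sigma\cap B_r(x)$ is covered by $C(N)\eta^{1-N}$ balls of radius $\eta r$ centred on $\Sigma$. We iterate this covering and then let $\eta\to0$. It follows that compact subsets of $\Sigma$ have upper Minkowski dimension at most $N-1$.

Call $x\in\Sigma$ *thin at scale $r$* if $\Sigma\cap B_r(x)$ lies within distance $r^{1+\delta/2}$ of an $(N-2)$-plane through $x$. For any $\epsilon>0$, the points that are thin at scale $r$ can be covered by
$$C_\epsilon\,r^{-(N-1)-\epsilon}\,r^{-(N-2)\delta/2}$$
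balls of radius $r^{1+\delta/2}$. Let $\Sigma_0$ be the set of points that are thin at infinitely many dyadic scales. Summing over scales gives
$$\dim_H\Sigma_0\le N-1-\frac{\delta}{2+\delta}.$$

Let $x\in\Sigma\setminus\Sigma_0$. For small dyadic $r$, the vectors $e(x,r)$ and $\pm e(x,2r)$ make an angle of at most $Cr^{\delta/2}$. Otherwise, intersecting the two slabs would make $x$ thin at scale $r$.

These angles are summable, so $\Sigma$ has a tangent hyperplane at $x$. By the cone criterion [Ma, Lemma 15.13], $\Sigma\setminus\Sigma_0$ is contained in countably many Lipschitz graphs.

**• Step 3. The bound is attained.** Take $\Omega=B_4$ and $u_0=\mathbf 1_{B_1\cup(B_3\setminus B_2)}$. Suppose that $w(t,x)=0$ for some $t>0$ and $|x|\in\{1,2\}$. Then $u(t,x)=0$. So $\Delta w=u-1<0$ near $x$ on the side of $\operatorname{supp}u_0$.

Hopf's lemma gives $\nabla w(t,x)\ne0$. This is impossible at a zero of a nonnegative $C^1$ function.

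Hence $T$ tends to zero at the boundary of the annulus $\{1<|x|<2\}$. Being radial and positive, it attains its maximum over the annulus on a sphere, and this sphere lies in $\Sigma$. This completes ii).

**• Step 4. Singular times.** By (6.2), $\dim_HT(\Sigma)\le(N-1)/2$. Let $N\ge3$ and $s>N-1$. Cover $\Sigma$ by sets $E_i\subset\Sigma$ of diameters $r_i$, with $\sum r_i^s$ arbitrarily small. By (6.2),
$$\int\sum_{i:\ t\in \overline{T(E_i)}}r_i^{s-2}\,dt\le C_1\sum_ir_i^s.$$
So $\mathcal H^{s-2}(\Sigma\cap\{T=t\})=0$ for almost every $t$. This proves iii).

**• Step 5. Dimensions $N\le3$.** By Theorem 1.4, it suffices to show that $T(\Sigma)$ has measure zero. For $N\le2$ this follows from iii). For $N=3$, (6.2) shows that $T$ maps $\mathcal H^2$-null subsets of $\Sigma$ to null sets. This disposes of $\Sigma_0$.

Parametrizing a Lipschitz graph, it remains to consider a bounded Borel set $E\subset\mathbb R^2$ and a function $F$ with $|F(x)-F(y)|\le C|x-y|^2$ on $E$. The points of $E$ that are not density points form a null set, so their image is null.

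Let $x$ be a density point and $n\in\mathbb N$. For small $r$, every $y\in E\cap B_r(x)$ can be joined to $x$ by $n$ steps in $E$, each of length at most $3r/n$. Hence $|F(y)-F(x)|\le9Cr^2/n$.

By the $5r$-covering lemma, the image of the density points has outer measure at most $C'/n$. Letting $n\to\infty$ proves iv). ∎

## 7. Open questions

i) **Smoothness at regular points.** We obtain $C^{1,\beta}$ regularity. We expect $C^\infty$, as for flat interfaces when $\alpha=1$ [KKV], but we do not prove it.

ii) **The exponent in a fixed dimension.** The exponent $2-2\alpha$ is optimal among those that hold in all dimensions. Proposition 6.1 and (4.3) give a strictly larger growth exponent at the interface when $N$ is fixed. We do not identify its best value.

iii) **The initial support.** Estimates (1.1) and (1.2) hold in all of $\Omega$. Our spatial results concern $\mathcal O$, and do not cover the part of the interface that waits on $\partial\operatorname{supp}u_0$.

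## Appendix A. A weak Harnack inequality

The following lemma is stated for nondivergence operators with a scalar coefficient. The proof uses the classical subordination formula.

**Lemma A.1.** *Let $\phi\ge0$ be bounded and continuous on $(-\infty,0]\times\overline B_{2r}$, locally Lipschitz in $t$ and $C^2$ in $x$. Suppose that*
$$\partial^\alpha\phi\ge A\Delta\phi,\qquad0<A_0\le A(t,x)\le A_1,\qquad\text{in }(-\eta,0]\times B_{2r}.$$
*Then for every $H>\eta$,*
$$\int_{-H}^{-\eta}\!\int_{B_r}\phi\le C\inf_{[-\eta/2,0]\times B_r}\phi,\qquad C=C(N,\alpha,A_0,A_1,r,\eta,H).$$

*Proof.* Take $g\in C_c^\infty(B_r)$ with $0\le g\le\int_{-H}^{-\eta}\phi(s,\cdot)\,ds$. Let $S_s$ be the stable subordinator with $\mathbb Ee^{-zS_s}=e^{-sz^\alpha}$. Let $e^{s\Delta}$ be the Dirichlet heat semigroup of $B_{2r}$. Define
$$\chi(t,\cdot)=\int_0^\infty\mathbb P(S_s\le t+\eta)\,e^{sA_0\Delta}g\,ds.$$
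This function is continuous and nondecreasing in $t$, and it vanishes for $t\le-\eta$ and on $\partial B_{2r}$. For $t>-\eta$ it is smooth in $x$ and locally Lipschitz in $t$. Taking Laplace transforms shows that $\partial^\alpha\chi-A_0\Delta\chi=g$ there.

Since $\partial^\alpha\chi\ge0$,
$$(\partial^\alpha-A\Delta)\chi=\Big(1-\frac A{A_0}\Big)\partial^\alpha\chi+\frac A{A_0}\,g\le\frac{A_1}{A_0}\,g.$$
Let $\tilde\phi=\phi\,\mathbf 1_{\{t\ge-\eta\}}$. Removing the past creates a source: for $-\eta<t\le0$,
$$(\partial^\alpha-A\Delta)\tilde\phi\ge c_\alpha\int_{-\infty}^{-\eta}\frac{\phi(s,\cdot)}{(t-s)^{1+\alpha}}\,ds\ge c_\alpha H^{-1-\alpha}g.$$
The maximum principle gives $\phi\ge c\chi$ on $[-\eta,0]\times B_{2r}$.

Now restrict the integral defining $\chi$ to $s\in[1,2]$. We have $\mathbb P(S_2\le\eta/2)>0$, and the heat kernel is bounded below on $B_r\times B_r$ at these times. Hence $\chi\ge c\int g$ on $[-\eta/2,0]\times B_r$. Take the supremum over $g$. ∎

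## References

[Ak] G. Akagi, Fractional flows driven by subdifferentials in Hilbert spaces, *Israel J. Math.* 234 (2019).

[ACV1] M. Allen, L. Caffarelli, A. Vasseur, A parabolic problem with a fractional time derivative, *Arch. Ration. Mech. Anal.* 221 (2016).

[ACV2] M. Allen, L. Caffarelli, A. Vasseur, Porous medium flow with both a fractional potential pressure and fractional time derivative, *Chin. Ann. Math. Ser. B* 38 (2017).

[AB] D. G. Aronson, Ph. Bénilan, Régularité des solutions de l'équation des milieux poreux dans $\mathbb R^N$, *C. R. Acad. Sci. Paris* 288 (1979).

[AG] D. G. Aronson, J. Graveleau, A self-similar solution to the focusing problem for the porous medium equation, *European J. Appl. Math.* 4 (1993).

[Ba] S. M. Bates, Toward a precise smoothness hypothesis in Sard's theorem, *Proc. Amer. Math. Soc.* 117 (1993).

[BC] Ph. Bénilan, M. G. Crandall, Regularizing effects of homogeneous evolution equations, in *Contributions to Analysis and Geometry*, Johns Hopkins Univ. Press, 1981.

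[BGI] M. Bonforte, M. P. Gualdani, P. Ibarrondo, Time-fractional porous medium type equations: sharp time decay and regularization, arXiv:2401.03234.

[Ca] L. Caffarelli, The obstacle problem revisited, *J. Fourier Anal. Appl.* 4 (1998).

[CC] L. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, Amer. Math. Soc., 1995.

[CF] L. Caffarelli, A. Friedman, Regularity of the free boundary of a gas flow in an $n$-dimensional porous medium, *Indiana Univ. Math. J.* 29 (1980).

[CVW] L. Caffarelli, J. L. Vázquez, N. Wolanski, Lipschitz continuity of solutions and interfaces of the $N$-dimensional porous medium equation, *Indiana Univ. Math. J.* 36 (1987).

[CW] L. Caffarelli, N. Wolanski, $C^{1,\alpha}$ regularity of the free boundary for the $N$-dimensional porous media equation, *Comm. Pure Appl. Math.* 43 (1990).

[CKM] C. Collins, I. Kim, S. Munoz, Space-time geometry of Hele-Shaw flow, arXiv:2608.16509.

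[DNA] J.-D. Djida, J. J. Nieto, I. Area, Nonlocal time porous medium equation with fractional time derivative, arXiv:1803.03413.

[FRS] A. Figalli, X. Ros-Oton, J. Serra, The singular set in the Stefan problem, *J. Amer. Math. Soc.* 37 (2024).

[GPV] D. Gómez-Castro, Ł. Płociniczak, J. L. Vázquez, Self-similar solutions to the time-fractional Porous-Medium Equation, arXiv:2604.09281.

[Ka] M. Kametaka, Large-time behavior and asymptotic profiles for time-fractional nonlinear diffusion equations via entropy methods, arXiv:2611.09858.

[KKV] C. Kienzler, H. Koch, J. L. Vázquez, Flatness implies smoothness for solutions of the porous medium equation, *Calc. Var. Partial Differential Equations* 57 (2018).

[LL] L. Li, J.-G. Liu, A discretization of Caputo derivatives with application to time fractional SDEs and gradient flows, *SIAM J. Numer. Anal.* 57 (2019).

[LWZ] J. Liu, J. Wang, M. Zhou, Free boundary regularity for the porous medium equation, arXiv:2610.25740.

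[Ma] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge Univ. Press, 1995.

[Za] R. Zacher, A De Giorgi–Nash type theorem for time fractional diffusion equations, *Math. Ann.* 356 (2013).
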